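\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Computing the Lower Envelope or a Single Face\\ of Many Arcs in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the lower envelope of $n$ continuous, possibly partially defined functions, any two of which meet at most $s$ times, can be computed deterministically in $O(n\log n)$ time, for every fixed $s$. This is optimal. It removes the Davenport--Schinzel factor from the bound $O(\lambda_s(n)\log n)$ of Atallah, and from the bound $O(\lambda_{s+1}(n)\log n)$ of Hershberger for partial functions. We also obtain the optimal output-sensitive bound $O(n\log h)$, where $h$ is the size of the envelope. We then show that a single face in an arrangement of $n$ arcs can be computed in optimal $O(n\log n)$ expected time, improving the bound $O(\lambda_{s+2}(n)\log n)$ of Chazelle et al. The algorithms build strips and regions resembling those behind Har-Peled's combination theorem, whose strip argument we use for the output-sensitive bound. They make no algebraic assumption on the arcs.
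\end{abstract}

\section{Introduction}

Let $\Gamma$ be a collection of $n$ $x$-monotone arcs in the plane, no two of which have more than $s$ common points, where $s\ge1$ is a constant. The \emph{lower envelope} of $\Gamma$ is the pointwise minimum of the arcs, viewed as partial functions. A \emph{face} of the arrangement $A(\Gamma)$ is a connected component of the complement of their union. The envelope, and also any one face, has $O(\lambda_{s+2}(n))$ edges, where $\lambda_s(n)$ is the maximum length of a Davenport--Schinzel sequence of order $s$ on $n$ symbols \cite{GSS89,SA95}. For $s\ge3$ the function $\lambda_s(n)$ is superlinear \cite{HS86}, but it is always $O(n\log^* n)$ \cite{Sze74}. See \cite{SA95} for the many problems that reduce to constructing an envelope or a face.

We are interested in the time needed for these two constructions. Both take $\Omega(n\log n)$ time, and the size of the output is well below this bound. Nevertheless, the known running times multiply the two quantities. Atallah \cite{Ata85} computed the envelope in $O(\lambda_s(n)\log n)$ time for totally defined functions; the same method takes $O(\lambda_{s+2}(n)\log n)$ time for partial ones. Hershberger \cite{Her89} improved the latter bound to $O(\lambda_{s+1}(n)\log n)$. These bounds are optimal only when $s\le2$ for total functions, and when $s=1$ for partial functions. For a single face, Guibas, Sharir and Sifrony \cite{GSS89} obtained $O(\lambda_{s+2}(n)\log^2n)$ time, and Chazelle et al.\ \cite{CEGSS93} obtained $O(\lambda_{s+2}(n)\log n)$ expected time. For segments there is also a deterministic $O(n\alpha^2(n)\log n)$ algorithm \cite{AGR95}; see \cite{Wan26} for a recent account. To our knowledge, no better bounds have been published.

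The reason for the product is the same in all these algorithms. Whether they merge two halves or insert arcs in random order, they pass through $\log n$ scales, and pay the Davenport--Schinzel factor at each of them. In the following related result, that factor depends only on a small parameter.

\begin{theorem}[Har-Peled \cite{Har99}]\label{thm:HP}
Let $\Gamma$ be the union of $t$ collections, whose lower envelopes (or whose faces containing a given point) have total complexity $C$. Then the lower envelope of $\Gamma$ (respectively, the face of $A(\Gamma)$ containing the point) has complexity $O\bigl(\frac{\lambda_{s+2}(t)}{t}C\bigr)$.
\end{theorem}

The proof cuts the plane into strips (or the boundary of the face into blocks), so that only $O(t)$ arcs compete in each strip, and the total number of competitors over all strips is $O(C)$. The Davenport--Schinzel bound is then applied inside each strip. If we had such strips with $t=\log^{O(1)}n$ and $C=O(n)$, the classical algorithm would finish in $o(n\log n)$ time. We are not given collections that yield these parameters. We show that the strips can be built directly, while the total number of competitors stays $O(n)$ throughout.

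In Section~\ref{sec:strips} we do this for envelopes, and obtain a deterministic $O(n\log n)$ algorithm. The main tool, given in Section~\ref{sec:sig}, discards superfluous competitors in constant amortized time each. In Section~\ref{sec:overlay} we deduce that the $t$ envelopes of Theorem~\ref{thm:HP} can be merged in $O(C\log t)$ time, and that an envelope with $h$ edges can be computed in $O(n\log h)$ time. The latter bound was known for segments \cite{Cha96,NY98}; for general curves the bound of \cite{NY98} has an additional Davenport--Schinzel factor.

In Section~\ref{sec:face} we compute a single face in $O(n\log n)$ expected time. Here the strips are replaced by small regions in the face of a random sample. We prove in Section~\ref{sec:local} that an arc visits only $O(1)$ regions on average, and we show in Section~\ref{sec:batch} how to process all the arcs visiting a region together. As an application, the general motion-planning problem with two degrees of freedom of \cite{GSS89} can be solved in $O(n\log n)$ expected time.

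We use the customary model of computation. In constant time we can obtain the endpoints of an arc or the intersection points of two arcs, and compare the abscissae of two such points. We can also compare an arc vertically with such a point, or with another arc at such an abscissa or immediately to either side of it (or at $\pm\infty$). Otherwise we use a RAM with $O(\log n)$-bit words. All constants depend on $s$, and $n$ is assumed to be large in terms of $s$. Logarithms are binary, and we put
\[
 \ell=\lceil\log n\rceil,\qquad \beta(n)=\max_{k\le n}\frac{\lambda_{s+2}(k)}{k}=O(\log^*n).
\]

\section{Computing the Lower Envelope}

\subsection{Introduction}

Let $F$ be a set of $n$ continuous functions, each defined on a closed, possibly unbounded interval of positive length, such that any two graphs meet at most $s$ times. No general position is assumed in this section.

\begin{theorem}[Envelope Theorem]\label{thm:env}
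The lower envelope of $F$ can be computed deterministically in $O(n\log n)$ time, and this is optimal in the algebraic decision tree model.
\end{theorem}

The lower bound is standard: the envelope of the tangents to $y=-x^2$ at $n$ given abscissae lists these abscissae in sorted order.

For the upper bound, extend each function by $+\infty$ outside its domain. Say that $f$ \emph{precedes} $g$ at $x$ if $f(x)<g(x)$, breaking ties by index. Let $X(f,g)$ consist of the abscissae of the endpoints and of the common points of $f$ and $g$. Then
\[
 |X(f,g)|\le b:=s+4 ,
\]
and on an open interval disjoint from $X(f,g)$, one of $f,g$ precedes the other throughout. Call $x$ \emph{generic} if it belongs to none of these sets. It suffices to find the \emph{pieces} of the envelope, which are the maximal open intervals in which the first function is the same at all generic points. The edges of the envelope are obtained by clipping each piece to the domain of its function. An envelope with $h$ edges has at most $2h+1$ pieces. Thus $k$ functions give $O(k\beta(k))$ pieces, and the classical divide-and-conquer algorithm \cite{Ata85} finds them in $O(k\beta(k)\log k)$ time.

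\begin{defn}
A \emph{strip system} is a subdivision of the $x$-axis, by finitely many points, into open intervals $\sigma_0,\ldots,\sigma_{M-1}$ (the \emph{strips}, from left to right), together with lists $F_i\subseteq F$, such that at every generic $x\in\sigma_i$ the first function of $F$ belongs to $F_i$. Its \emph{weight} is $\sum_i|F_i|$.
\end{defn}

We first show how to keep the weight of a strip system linear, and then how to make its lists short.

\subsection{Signatures and Pruning}\label{sec:sig}

The next lemma is a form of the dyadic argument used to bound Davenport--Schinzel sequences that consist of few blocks \cite{HS86,Niv10}. It is closely related to the stabbing of interval chains in \cite{AKNSS08}.

\begin{lemma}\label{lem:sig}
Let $j\ge2$ be a constant, let $d\ge1$, and let $M\le2^d$. To every set $P\subseteq\{0,\ldots,M-1\}$ of size $2^{j-1}$ one can assign one of at most $Md^{j-1}$ \emph{signatures}, with the following property. A signature determines $j$ pairwise disjoint intervals of integers, one of them a singleton, and each of these intervals meets every set having that signature. After $O(2^d)$ preprocessing, the signature of $P$ and its intervals can be computed in constant time.
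\end{lemma}

\begin{proof}
Regard $0,\ldots,2^d-1$ as the leaves of a complete binary tree, and put $P_1=P$. For $i=1,\ldots,j-1$, let $v_i$ be the lowest common ancestor of $P_i$. Both children of $v_i$ have elements of $P_i$ below them. Let $P_{i+1}$ be the larger of these two parts (the left one in case of a tie), and let $I_i$ be the set of all leaves below the other child. Since $|P_i|\ge2^{j-i}$, the process is well defined. Put $x=\min P_j$ and $I_j=\{x\}$.

The intervals $I_1,\ldots,I_j$ are disjoint and all meet $P$. The signature consists of $x$ and the depths of $v_1,\ldots,v_{j-1}$. It determines the intervals, because $v_i$ is an ancestor of $x$ and $I_i$ belongs to the child of $v_i$ that is not above $x$. The depth of $v_i$ is read from the highest bit in which $\min P_i$ and $\max P_i$ differ, using a table of size $2^d$.
\end{proof}

\begin{lemma}[Pruning Lemma]\label{lem:prune}
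Put $c=2^b$. Given a strip system with $M\le n/\ell^b$ strips and weight $W$, one can delete entries from its lists, in $O(W+n)$ time, so that it remains a strip system and has weight at most $2cn$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sig} with $j=b+1$ and $d=\ell$. There are at most $M\ell^b\le n$ signatures, and we keep an array with one slot for each. An \emph{entry} of $f$ is an index $i$ with $f\in F_i$. Initially all entries are \emph{free} and all slots are empty.

As long as some function $f$ has at least $c$ free entries, form a \emph{packet} of $c$ of them and compute its signature. If the slot of this signature is empty, store the packet there; its entries are no longer free.

Otherwise the slot holds a packet of some function $g$. The two packets share the index in the singleton interval, whereas packets of one function are disjoint, so $g\ne f$. The $b+1$ intervals of the signature correspond to $b+1$ disjoint open intervals of the $x$-axis, each spanned by consecutive strips. One of them, $J$, is disjoint from $X(f,g)$. Hence one of the two functions, say $g$, precedes the other throughout $J$. The packet of $f$ has an entry $i$ with $\sigma_i\subseteq J$. Since $f$ is nowhere first in $\sigma_i$, we may delete it from $F_i$. We do so, empty the slot, and declare the other entries of both packets free.

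Each step takes constant time, if we maintain a stack of the functions with at least $c$ free entries. There are at most $W$ deletions. Each packet formed either takes part in a deletion or is still stored at the end, so at most $2W+n$ packets are formed. At the end there are fewer than $cn$ free entries, and at most $cn$ stored ones.
\end{proof}

\subsection{Constructing the Strips}\label{sec:strips}

A long list is shortened by pairing its functions, as in the algorithm of Kirkpatrick and Seidel \cite{KS86}.

\begin{lemma}\label{lem:split}
A strip whose list has size $k\ge10$ can be replaced, in $O(k)$ time, by at most $2b+1$ strips whose lists have size at most $4k/5$.
\end{lemma}

\begin{proof}
Form $\lfloor k/2\rfloor$ disjoint pairs from the list, and collect the points of their sets $X(f,g)$ that lie in the strip. This is a multiset of size at most $bk/2$. Cut the strip at the points whose ranks are multiples of $\lceil k/4\rceil$. There are at most $2b$ such points, and linear-time selection finds them.

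Each new strip contains at most $k/4$ points of the multiset. So for at least $(k-1)/2-k/4$ pairs, one function precedes the other throughout the new strip, and we omit the other from its list. At most $3k/4+1/2\le4k/5$ functions remain.
\end{proof}

Repeated splitting alone would multiply the weight by a constant at every level. Alternating it with pruning prevents this.

\begin{theorem}[Strip Theorem]\label{thm:strip}
A strip system of weight $O(n)$, with $O(n)$ strips and with all lists of size $O(\log^{b+1}n)$, can be computed deterministically in $O(n\log n)$ time.
\end{theorem}

\begin{proof}
Put $K=32bc\,\ell^{b+1}$, and start with a single strip whose list is $F$. In each round, apply Lemma~\ref{lem:split} once to every strip whose list is longer than $K$, and then apply Lemma~\ref{lem:prune} to the whole system. Stop when no list is longer than $K$.

After $i$ rounds every list has size at most $\max\{K,(4/5)^in\}$, so there are at most $4\ell$ rounds. We verify by induction that every round starts with weight at most $2cn$, and that Lemma~\ref{lem:prune} is applicable. A round that starts with this weight splits at most $2cn/K$ strips, and so adds at most $4bcn/K$ strips. Thus we always have
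\[
 M\le1+4\ell\cdot\frac{4bcn}{K}=1+\frac{n}{2\ell^b}\le\frac{n}{\ell^b}.
\]
Splitting raises the weight to at most $(2b+1)2cn$, and pruning returns it to at most $2cn$. Each round therefore takes $O(n)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
Construct the strip system of Theorem~\ref{thm:strip}. Compute the envelope of each list $F_i$ by the classical algorithm, clip it to $\sigma_i$, and concatenate the results, joining adjacent pieces of the same function. As in the proof of Theorem~\ref{thm:HP}, the Davenport--Schinzel bound is applied only inside the strips, and this step takes time
\[
 O\Bigl(\sum_i|F_i|\,\beta(K)\log K\Bigr)=O(n\log^*n\,\log\log n). \qedhere
\]
\end{proof}

\subsection{Overlays of Envelopes and Output-Sensitive Bounds}\label{sec:overlay}

Here is an algorithmic counterpart of Theorem~\ref{thm:HP}, using the strips of its original proof.

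\begin{corollary}
Let $F$ be the union of $t\ge2$ nonempty collections whose envelopes are given and have $C$ pieces in total. Then the envelope of $F$ can be computed in $O(C\log t)$ time.
\end{corollary}

\begin{proof}
Merge the $t$ sorted lists of breakpoints, and cut the axis at every $t$-th one. This yields $O(C/t)$ strips, each meeting at most $2t$ of the given pieces. Apply Theorem~\ref{thm:env} in each strip.
\end{proof}

For the output-sensitive bound we combine such strips with the grouping and guessing technique of Chan \cite{Cha96}.

\begin{theorem}\label{thm:out}
If the lower envelope of $F$ has $h\ge2$ edges, then it can be computed deterministically in $O(n\log h)$ time, and this is optimal.
\end{theorem}

\begin{proof}
The lower bound holds already for lines \cite{KS86}. For $H\ge2$ we describe a procedure that takes $O(n\log H)$ time, and succeeds whenever the envelope has at most $H$ pieces. Running it with $H=2^{2^i}$, for $i=0,1,\ldots$, until it succeeds proves the theorem. If $H^2\ge n$, we just use Theorem~\ref{thm:env}.

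Otherwise, divide $F$ into $t\le2n/H^2$ groups of size at most $H^2$, and compute their envelopes by Theorem~\ref{thm:env}. This takes $O(n\log H)$ time, and yields $C=O(n\beta(H^2))=O(n\log H)$ pieces. Mark every $H$-th breakpoint of each envelope. By repeated median finding, cut the axis at no more than $H$ of the marks, so that each open strip contains at most $C/H^2$ marks. This takes $O((C/H)\log H)$ time.

An envelope with $\mu$ marks in a strip has at most $(\mu+1)H$ pieces meeting it. So the list of the functions whose pieces meet a strip has size at most $C/H+tH=O((C+n)/H)$. All these lists are found in $O(C+tH)$ time.

Now trace the envelope from left to right. In one step, a scan of the current list finds the first function immediately to the right of the current abscissa. A second scan finds where this function is first overtaken, or that it remains first until the strip ends. If the envelope has at most $H$ pieces, then $2H$ steps suffice, and we give up after that many. The tracing takes $O(C+n)$ time.
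\end{proof}

Applying Theorem~\ref{thm:out} to negated support functions, we remove the extra factor from the convex hull bound of Nielsen and Yvinec \cite{NY98}:

\begin{corollary}
Consider $n$ compact convex sets in the plane, whose support functions admit the primitive operations and pairwise agree in at most $s$ directions. Their convex hull can be computed in $O(n\log h)$ time, where $h\ge2$ bounds its complexity.
\end{corollary}

\section{Computing a Single Face}\label{sec:face}

\subsection{Introduction}

Let $\Gamma$ be a set of $n$ bounded $x$-monotone arcs, any two of which meet at most $s$ times, and let $p$ be a point on none of them. We make the usual general position assumption: arcs meet only by crossing at interior points, no three arcs are concurrent, and the vertices of $A(\Gamma)$ (crossings and endpoints) and $p$ have distinct abscissae.

\begin{theorem}[Single Face Theorem]\label{thm:face}
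The face of $A(\Gamma)$ containing $p$ can be computed in $O(n\log n)$ expected time, and this is optimal in the algebraic decision tree model.
\end{theorem}

The lower bound follows as before, using long segments in place of the tangent lines. For the upper bound we rely on two published results.

\begin{theorem}[\cite{GSS89}]\label{thm:GSS}
A single face in an arrangement of $k$ arcs as above has complexity $O(\lambda_{s+2}(k))$, and can be computed in $O(\lambda_{s+2}(k)\log^2k)$ time.
\end{theorem}

\begin{theorem}[\cite{LT80}]\label{thm:LT}
Given a planar graph with $N$ vertices and $g\ge1$, one can find, in $O(N\log N)$ time, $O(N/\sqrt g)$ vertices whose removal leaves components with at most $g$ vertices each.
\end{theorem}

Write $\beta=\beta(n)$. For $R\subseteq\Gamma$, let $\Phi(R)$ be the face of $A(R)$ containing $p$. A \emph{corner} of $\Phi(R)$ is an angular sector of this face between two consecutive edges at a vertex. Draw vertical \emph{walls} up and down from each vertex, inside $\Phi(R)$, until they meet an arc. This yields the decomposition $T(R)$ of $\Phi(R)$ into $O(|R|\beta)$ open trapezoids, possibly unbounded. Two trapezoids are \emph{neighbors} if they share a wall. This relation defines a planar graph of degree at most four. The \emph{conflict list} $L_\tau$ of $\tau\in T(R)$ consists of the arcs of $\Gamma$ that meet $\tau$.

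The floor and the ceiling of a trapezoid are its \emph{rims}. On the sphere, each component of the complement of $\Phi(R)$ is bounded by a closed \emph{walk}, which is a cyclic sequence of rims. An edge having $\Phi(R)$ on both sides is traversed twice. Consecutive rims of a walk belong to the same trapezoid, to neighbors, or (at an endpoint of an arc) to trapezoids with a common neighbor.

Here is an outline of the proof.
\begin{itemize}
\item We compute the conflict lists for a sequence of $O(\log\log n)$ nested random samples. Their total size for one sample is $O(n\beta)$, in expectation (Section~\ref{sec:sample}).
\item To enlarge the sample by a factor of $t$, we can afford $O(n\log t)$ time, but not $O(\log t)$ time per conflict. We therefore group the trapezoids into regions of polylogarithmic size. The lists of the regions have expected total size $O(n)$ (Section~\ref{sec:local}).
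\item In each region, all the listed arcs are intersected with the boundary of the next face, at a cost of $O(\log t)$ per arc (Section~\ref{sec:batch}).
\item When all lists have polylogarithmic size, we apply Theorem~\ref{thm:GSS} inside each trapezoid (Section~\ref{sec:alg}).
\end{itemize}

\subsection{Random Samples}\label{sec:sample}

Let $\gamma_1,\ldots,\gamma_n$ be a random permutation of $\Gamma$, and let $R_i=\{\gamma_1,\ldots,\gamma_i\}$. Fix an integer $1\le\bar r\le n/4$. Choose $r$ uniformly from $\{\bar r,\ldots,2\bar r-1\}$, independently of the permutation, and put $R=R_r$. We define three quantities.
\begin{itemize}
\item For $f\notin R$, let $\delta(f)$ be the number of trapezoids of $T(R)$ that are not in $T(R\cup\{f\})$.
\item For $f\notin R$, let $u(f)$ be the number of components of the complement of $\Phi(R)$ that $f$ meets.
\item Let $Y$ be the number of triples $(f,\xi,g)$ such that $f,g\notin R$ are distinct, $\xi$ is a corner of $\Phi(R\cup\{f\})$ whose vertex lies on $f$, and $\xi$ is not a corner of $\Phi(R\cup\{f,g\})$.
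\end{itemize}
The following estimates use backward analysis, in the manner of \cite{CEGSS93,BDS95}, and the standard tail bound for random samples \cite{CS89}.

\begin{lemma}\label{lem:sample}
\begin{enumerate}
\item[(a)] $\Ex\sum_{\tau\in T(R)}|L_\tau|\le\Ex\sum_{f\notin R}\delta(f)=O(n\beta)$.
\item[(b)] $\Ex\sum_{f\notin R}u(f)=O(n)$.
\item[(c)] $\Ex Y=O(n^2\beta/\bar r)$.
\item[(d)] There is a constant $C_0$ such that, with probability at least $1-n^{-3}$, for all $1\le i\le i'\le n$, each trapezoid of $T(R_i)$ meets at most $C_0(i'/i)\ell$ arcs of $R_{i'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert the arcs one by one. A trapezoid or a corner is defined by at most four arcs, and it survives the removal of any other arc. There are $O(i\beta)$ of them after step $i$. So the expected number created at step $i$ is $O(\beta)$. Let $D_i$ be the number destroyed at step $i$. Apart from the initial trapezoid, everything destroyed was created earlier, and so
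\begin{equation}\label{eq:destroy}
 \sum_{i\le2\bar r+1}\Ex D_i=O(\bar r\beta).
\end{equation}

(a) An arc destroys every trapezoid that it meets. For a fixed $r$, given $R_r$, the arc $\gamma_{r+1}$ is uniformly distributed outside $R_r$. Hence $\Ex\sum_f\delta(f)\le n\,\Ex D_{r+1}$. Average over $r$ and use \eqref{eq:destroy}.

(b) Inserting $f$ joins $u(f)$ components of the complement into one, and every part of the old face that is cut off is attached to $f$. So the number of components increases by at most $1-u(f)$. This number is initially zero and is never negative. Thus the values of $u$ at the first $2\bar r$ insertions add up to at most $2\bar r$. Average over $r$ as in (a).

(c) For a fixed $r$, the expectation of $Y$ is at most $n^2$ times the expected number of corners on $\gamma_{r+1}$ that are destroyed at step $r+2$. Condition on the set $R_{r+1}$ and on $\gamma_{r+2}$. This fixes the destroyed corners. Each of them lies on at most two arcs, and $\gamma_{r+1}$ is uniform in $R_{r+1}$. Hence $\Ex Y\le2n^2\,\Ex D_{r+2}/(r+1)$, and we average again.

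(d) There are $O(n^4)$ possible trapezoids. Given $R_{i'}$, a trapezoid meeting more than $k$ of its arcs meets no arc of $R_i$ with probability at most $e^{-ki/i'}$. Take a union bound over the trapezoids and over $i,i'$.
\end{proof}

\subsection{An Arc Visits Few Regions}\label{sec:local}

Put
\[
 j=3(s+1)^2+1,\qquad K=\ell^{j+1}.
\]
Apply Theorem~\ref{thm:LT}, with $g=K^4$, to the neighbor graph of $T(R)$. Each resulting component, and each removed trapezoid by itself, is called a \emph{region}. A trapezoid is \emph{exposed} if it has a neighbor in another region. There are $O(r\beta/K^2)$ exposed trapezoids. The list of a region $\rho$ is $L_\rho=\bigcup_{\tau\in\rho}L_\tau$.

The following theorem plays the role of the linear weight bound in Theorem~\ref{thm:strip}.

\begin{theorem}\label{thm:local}
$\Ex\sum_\rho|L_\rho|=O(n)$.
\end{theorem}

We need a variant of the alternation argument of \cite{GSS89}. By a corner \emph{at} a crossing of an arc with a rim, we mean a corner that has this crossing as its vertex and lies on the side of the rim's trapezoid.

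\begin{lemma}\label{lem:alt}
Let $f,g\notin R$ be distinct arcs. No walk of $\Phi(R)$ has $j$ disjoint contiguous portions, each of which contains both a crossing with $f$ and a crossing with $g$ at which $\Phi(R\cup\{f,g\})$ has corners.
\end{lemma}

\begin{proof}
Suppose there are such portions, and choose the two crossings in each. Removing $f\cap g$ cuts each of $f,g$ into at most $s+1$ subarcs. By the choice of $j$, there are subarcs $f'\subseteq f$ and $g'\subseteq g$ that contain the chosen crossings of four of the portions. Note that $f'\cap g'=\emptyset$. We thus get crossings $z_1,z_2,z_3,z_4$, in this order along the walk, with $z_1,z_3\in f'$ and $z_2,z_4\in g'$.

Join the corner at $z_1$ to the corner at $z_3$ by a simple path $\pi$ inside $\Phi(R\cup\{f,g\})$. Similarly join $z_2$ to $z_4$ by a simple path $\pi'$, transversal to $\pi$. On the sphere, the walk bounds an open disc that contains $\Phi(R)$. The two paths are crosscuts of this disc with interleaving ends, so they cross an odd number of times. Close $\pi$ along $f'$, and close $\pi'$ along $g'$. This adds no common point. We obtain two closed curves on the sphere that cross an odd number of times, a contradiction.
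\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
A walk with at most $2K$ rims is declared a single \emph{short block}. Every other walk is cut into \emph{long blocks}, each of between $K$ and $2K$ consecutive rims. A block is \emph{mixed} if it contains a rim of an exposed trapezoid. If consecutive rims belong to different regions, then one of their two trapezoids is exposed. So all the rims of an unmixed block belong to one region. The proof has four steps.

(1) \emph{Reduction to blocks.} Call a trapezoid \emph{bad} if it is exposed or has a rim in a mixed block. There are $O(r\beta/K)$ bad trapezoids. When the event in Lemma~\ref{lem:sample}(d) holds, their lists have total size $O((r\beta/K)(n/r)\ell)=O(n)$. The failure of this event contributes $O(1)$ to the expectation, since $\sum_\tau|L_\tau|=O(n^3)$ always.

Let $f\in L_\rho$. Follow $f$ to the right from a point in a trapezoid of $\rho$, until it ends, reaches a rim, or is about to pass into another region. The first case accounts for at most $n$ pairs $(f,\rho)$. In the other cases, either $f$ meets a bad trapezoid of $\rho$, or it crosses an unmixed block, which determines $\rho$. It therefore suffices to count the pairs $(f,B)$ such that $f\notin R$ crosses a rim of the block $B$. An arc $f$ crosses at most $u(f)$ walks. By Lemma~\ref{lem:sample}(b), we may restrict attention to long blocks.

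(2) \emph{Hidden pairs.} Call $(f,B)$ \emph{hidden} if $\Phi(R\cup\{f\})$ has no corner at a crossing of $f$ with $B$. In this case no trapezoid with a rim in $B$ belongs to $T(R\cup\{f\})$. Indeed, otherwise we could follow $B$ from that rim to the nearest crossing with $f$, keeping $\Phi(R\cup\{f\})$ at our side, and find a corner there. Since $B$ has at least $K$ rims, $f$ is in at most $2\delta(f)/K$ hidden pairs. By Lemma~\ref{lem:sample}(a), the expected number of hidden pairs is $O(n)$.

For every other pair $(f,B)$, fix a corner $\xi(f,B)$ of $\Phi(R\cup\{f\})$ at a crossing of $f$ with $B$.

(3) \emph{Packets.} Number the $O(\bar r\beta/K)$ long blocks so that the blocks of each walk are consecutive and in their order along it. For each arc $f$ and each walk, divide the blocks $B$ of that walk for which $\xi(f,B)$ is defined into packets of size $2^{j-1}$. Fewer than $2^{j-1}u(f)$ blocks are left over for $f$, which is $O(n)$ in expectation over all arcs. It remains to bound the number $X$ of packets. Give each packet its signature from Lemma~\ref{lem:sig}, with $d=O(\ell)$. The number of signatures is at most some fixed quantity
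\[
 \Sigma=O(\bar r\beta\ell^{j-1}/K)=O(\bar r\beta/\ell^2).
\]

(4) \emph{Collisions.} Consider two packets with the same signature. They share a block. So they lie on the same walk, and belong to different arcs $f$ and $g$. The intervals of the signature give $j$ disjoint contiguous portions of this walk, each containing a block from each packet. By Lemma~\ref{lem:alt}, one of the corners fixed for these blocks, say $\xi=\xi(f,B)$, is not a corner of $\Phi(R\cup\{f,g\})$. Thus $(f,\xi,g)$ is counted by $Y$.

This triple determines the two packets: $\xi$ determines $B$ and hence the packet of $f$, and $g$ has at most one packet with a given signature. So at most $Y$ pairs of packets have equal signatures. By the Cauchy--Schwarz inequality, $X^2\le\Sigma(X+2Y)$, which gives $X\le\Sigma+\sqrt{2\Sigma Y}$. Finally, by concavity and Lemma~\ref{lem:sample}(c),
\[
 \Ex X\le\Sigma+\sqrt{2\Sigma\,\Ex Y}=O\Bigl(\Sigma+\frac{n\beta}{\ell}\Bigr)=O(n). \qedhere
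\]
\end{proof}

\subsection{Intersecting Many Arcs with a Few Arcs}\label{sec:batch}

For algebraic arcs, the task of this section could be handled by point location in the space of their coefficients. Our arcs have no such representation, so we use a procedure resembling quicksort.

\begin{lemma}\label{lem:batch}
We are given at most $m$ red and $N$ blue bounded $x$-monotone arcs, where $m\ge2$. The red arcs have pairwise disjoint relative interiors, and a blue arc meets any other arc at most $s$ times. No endpoint or intersection point of a blue arc has the abscissa of a red endpoint. Then the $k$ red-blue intersection points can be reported in expected time $O(N\log m+k)+m^{O(1)}$.
\end{lemma}

\begin{proof}
The vertical lines through the red endpoints cut the plane into open \emph{columns}, and the red arcs into at most $2m^2$ \emph{sticks}. Order the sticks by column, and from bottom to top within a column. In a given column, the sticks below a blue arc form a prefix, those above it form a suffix, and the arc meets the others. So binary search locates the endpoints of each blue arc, and reports its intersections in the columns that contain them, in $O(N\log m+k)$ total time.

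Group the blue arcs according to the columns of their endpoints. For each of the $O(m^2)$ groups we start a recursion, on the sticks that lie strictly between these two columns. A node of the recursion is a pair $(G,U)$. Here $G$ is a nonempty set of blue arcs, and $U$ is a set of sticks, whose columns are spanned by all the arcs of $G$, and which contains all their unreported intersections. Put $q=64s$ and $D=\lceil\log_{8/7}(2m^2)\rceil$. If $|U|<q$, or if the depth of the node is $D$, we test all pairs in $G\times U$.

Otherwise choose a \emph{pivot} $g\in G$ uniformly at random. Compare it with every stick of $U$, and report its intersections. Divide $U$ into $q$ \emph{bundles}, each of at most $\lceil|U|/q\rceil$ consecutive sticks. The \emph{range} of a bundle is the smallest open interval of abscissae that contains its columns. For each $f\in G\setminus\{g\}$ and each bundle, answer the following questions in constant time.
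\begin{enumerate}
\item[(i)] Do $f$ and $g$ meet over the range of the bundle? If not, which of them is higher there?
\item[(ii)] Does the bundle lie in a single column, with $f$ passing entirely above its highest stick or entirely below its lowest stick?
\end{enumerate}
Obtain $U_f$ from $U$ as follows. Remove the bundles for which the answer to (ii) is yes. Also remove each stick $e$ such that $f$ is above $g$ over the range of its bundle and $g$ is entirely above $e$, or the same holds with ``below''. No removed stick meets $f$. The set $U_f$ depends only on the answers, for which there are at most $6^q$ possibilities. Recurse on each class of arcs with the same answers, computing its set of sticks only once.

There are $O(m^26^{qD})=m^{O(1)}$ nodes. An internal node costs $O(m^2+|G|)$, and each blue arc is in one node per level. Apart from the leaves at depth $D$, the time is thus $O(N\log m+k)+m^{O(1)}$. To bound the cost of these leaves, consider an internal node. Let $\nu=|G|$, let $\nu_e$ be the number of arcs of $G$ that meet $e\in U$, and put $U_g=\emptyset$. We claim that
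\begin{equation}\label{eq:drift}
 \Ex\sum_{f\in G}|U_f|\le\frac78\,\nu|U|+\frac12\sum_{e\in U}\nu_e .
\end{equation}

Call $(f,g)\in G\times G$ \emph{good} for $e$ if both arcs miss $e$, and either $f=g$, or $g$ lies between $e$ and $f$ at the left end of the column of $e$. If $\nu_+$ arcs pass above $e$ and $\nu_-$ pass below it, the number of good pairs is
\[
 \binom{\nu_++1}{2}+\binom{\nu_-+1}{2}\ge\frac{(\nu-\nu_e)^2}{4}\ge\frac{\nu^2}{4}-\frac{\nu\nu_e}{2}.
\]
Hence the pairs that are not good contribute at most $\frac34\nu|U|+\frac12\sum_e\nu_e$ to the left side of \eqref{eq:drift}.

Now fix $f\neq g$, and suppose that $(f,g)$ is good for $e$ and yet $e\in U_f$. Then $f$ and $g$ meet over the range of the bundle of $e$. Fix one of their at most $s$ common points, and let $\kappa$ be its column. At most two bundles have a range containing $\kappa$ without lying in $\kappa$. A bundle that lies in $\kappa$, survives (ii), and has a stick missed by $f$, must contain the last stick below $f$ or the first stick above $f$, among the sticks of $U$ in $\kappa$. There are at most two such bundles. So the number of sticks $e$ in question is at most $4s\lceil|U|/q\rceil\le|U|/8$. This proves \eqref{eq:drift}.

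Let $P_i$ be the sum of $|G||U|$ over the nodes at depth $i$. Then $P_0\le2m^2N$, and \eqref{eq:drift} gives $\Ex P_{i+1}\le\frac78\Ex P_i+k/2$. Therefore $\Ex P_D\le N+4k$, which bounds the cost of the remaining leaves.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}

We first describe one stage. Let $t\ge\ell$ be an integer with $t\bar r\le n/4$. Let $R=R_r$ and $R'=R_{r'}$, where $r$ and $r'$ are chosen as in Section~\ref{sec:sample}, for $\bar r$ and for $t\bar r$, respectively. Thus $r<r'\le2tr$. Write $T=T(R)$ and $T'=T(R')$.

\begin{lemma}\label{lem:stage}
There is a constant $a\ge2$, depending only on $s$, with the following property. Suppose that $T$ and its conflict lists are given, and that no trapezoid of $T$ meets more than $2C_0t\ell$ arcs of $R'$. Then, for fixed $R$ and $R'$, we can compute $T'$ and its conflict lists in expected time
\[
 O\Bigl(\bar rt^a+\Bigl(n+\sum_\rho|L_\rho|\Bigr)\log t+\sum_{\tau\in T}|L_\tau|+\sum_{\tau'\in T'}|L_{\tau'}|\Bigr).
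\]
\end{lemma}

\begin{proof}
(1) Compute $T'$ by Theorem~\ref{thm:GSS} and a sweep. Compute the regions of $T$ and their lists. By another sweep, compute the \emph{cells}, which are the nonempty sets $\tau\cap\tau'$ with $\tau\in T$ and $\tau'\in T'$. Since $\Phi(R')\subseteq\Phi(R)$, a cell is the part of $\tau'$ over the $x$-range of $\tau$. The cells in $\tau$ belong to the vertical decomposition of the subdivision of $\tau$ by the arcs of $R'$, so there are $O(t^2\ell^2)$ of them. Preprocess the cells in each $\tau$ for point location, by cutting them into vertical slabs. Since $t\ge\ell$, this step takes $\bar rt^{O(1)}+O(n+\sum_\tau|L_\tau|)$ time.

(2) Scan the lists to find the trapezoid of $T$, if any, that contains the left endpoint of each arc outside $R'$. Locate the endpoint among the cells of this trapezoid, in $O(\log t)$ time.

(3) For each region $\rho$, apply Lemma~\ref{lem:batch} twice. The blue arcs are those of $L_\rho\setminus R'$. The red arcs are first the floors, and then the ceilings, of the cells inside $\rho$. In each call the red arcs have disjoint relative interiors, and their number is $O(K^4t^2\ell^2)=t^{O(1)}$. The condition on abscissae follows from general position.

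An arc $f\notin R'$ that crosses a rim of $\tau'\in T'$ does so on the floor or ceiling of a unique cell $\tau\cap\tau'$, and then $f\in L_\tau$. So every such crossing is reported, once for each rim containing it. Their number is at most $2s\sum_{\tau'}|L_{\tau'}|$. The terms $m^{O(1)}$ add up to $\bar rt^{O(1)}$.

(4) Each component of $f\cap\Phi(R')$ starts at the left endpoint of $f$ or at a crossing with a rim of $T'$. All these starting points are now known, with their trapezoids. Trace each component to the right, passing from a trapezoid to a neighbor in constant time, and add $f$ to the lists encountered. An arc enters a trapezoid at most $2s+1$ times, so this takes $O(\sum_{\tau'}|L_{\tau'}|)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
Put $\bar r_0=1$ and $t_i=\lfloor(n/\bar r_i)^{1/a}\rfloor$. As long as $t_i\ge\ell$, put $\bar r_{i+1}=t_i\bar r_i$. Then $\bar r_{i+1}\le n/t_i^{a-1}\le n/4$. Each step multiplies $\log(n/\bar r_i)$ by at most $1-1/(2a)$, so there are $O(\log\log n)$ steps. Also, $\sum_i\log t_i\le\log n$, where the sum is over these steps.

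Draw one random permutation, and choose a sample size in $[\bar r_i,2\bar r_i)$ for each $i$. The lists of the first sample are found in $O(n)$ time, and we pass from each sample to the next by Lemma~\ref{lem:stage}. If the lists ever reveal that the event of Lemma~\ref{lem:sample}(d) has failed, we abandon the computation and apply Theorem~\ref{thm:GSS} to $\Gamma$. This adds $O(1)$ to the expected time.

We have $\bar r_it_i^a\le n$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:sample}(a), stage $i$ takes $O(n\log t_i+n\beta)$ expected time. All the stages together take
\[
 O(n\log n+n\beta\log\log n)=O(n\log n).
\]

Let $T$ be the decomposition for the last sample. For this sample $n/\bar r_i<\ell^a$, so all lists have size $O(\ell^{a+1})$. Their expected total size is $O(n\beta)$. For $\tau\in T$, call the components of $\tau\setminus\bigcup L_\tau$ its \emph{parts}. The set $\Phi(\Gamma)\cap\tau$ is a union of parts. Each of these either borders a wall of $\tau$, or is the whole of $\Phi(\Gamma)$ and contains $p$.

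Let $\Gamma_\tau$ consist of the rims of $\tau$ and the arcs of $L_\tau$, clipped to the $x$-range of $\tau$ (ties among the new endpoints are resolved symbolically). A part that borders a wall lies in the unbounded face of $A(\Gamma_\tau)$. Compute this face by Theorem~\ref{thm:GSS}, and also the face containing $p$ if $p\in\tau$. Intersecting them with $\tau$, we obtain all the parts that border a wall or contain $p$.

Every wall of $T$ is cut by the arcs into intervals, and each interval borders one part on either side. Sort the intervals along each wall and link these two parts. The parts reachable from the one containing $p$ make up $\Phi(\Gamma)$. The expected time for this last step is
\[
 O\Bigl(\Ex\sum_{\tau\in T}(1+|L_\tau|)\,\beta\log^2\ell\Bigr)=O\bigl(n\beta^2(\log\log n)^2\bigr)=O(n\log n). \qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{thm:face} extends in the usual way to Jordan arcs with $O(1)$ given points of local $x$-extremum each. Cut the arcs at these points, and prolong consecutive subarcs symbolically so that they cross. This changes $n$ and $s$ by constant factors.
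\end{remark}

In the setting of \cite{GSS89}, the placements of a system with two degrees of freedom at which a contact occurs form $n$ such arcs in a parameter plane. The placements reachable from a given free placement form a single face. We thus obtain:

\begin{corollary}
In this setting, the set of placements reachable from a given free placement can be computed in $O(n\log n)$ expected time. Within the same bound, one can decide whether a given target placement is reachable.
\end{corollary}

The results are collected in Table~\ref{tab:bounds}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||c|c|}
\hline
Problem & Previous bound & This paper\\
\hline\hline
Envelope, total functions & $O(\lambda_s(n)\log n)$ \cite{Ata85} & $O(n\log n)$\\
\hline
Envelope, partial functions & $O(\lambda_{s+1}(n)\log n)$ \cite{Her89} & $O(n\log n)$\\
\hline
Envelope or hull of size $h$ & $O(n\beta(h)\log h)$ \cite{NY98} & $O(n\log h)$\\
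\hline
Single face (expected time) & $O(\lambda_{s+2}(n)\log n)$ \cite{CEGSS93} & $O(n\log n)$\\
\hline
\end{tabular}
\caption{Running times for $n$ curves with at most $s$ intersections per pair. The bounds in the last column are optimal.}
\label{tab:bounds}
\end{table}

\begin{remark}
The constants grow at least exponentially with $s$, and we have not tried to reduce them. The algorithm of Theorem~\ref{thm:face} is randomized, and we do not obtain the same bound deterministically for general arcs. The difficulty in imitating Lemma~\ref{lem:prune} is that Lemma~\ref{lem:alt} guarantees that some corner is cut off, but does not tell us which one.
\end{remark}

\begin{thebibliography}{AKNSS08}

\bibitem[AGR95]{AGR95} N.~M. Amato, M.~T. Goodrich, and E.~A. Ramos. Computing faces in segment and simplex arrangements. In \emph{Proc. 27th ACM Sympos. Theory Comput.}, 1995.

\bibitem[AKNSS08]{AKNSS08} N. Alon, H. Kaplan, G. Nivasch, M. Sharir, and S. Smorodinsky. Weak $\varepsilon$-nets and interval chains. \emph{J. ACM} 55(6), 2008.

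\bibitem[Ata85]{Ata85} M.~J. Atallah. Some dynamic computational geometry problems. \emph{Comput. Math. Appl.} 11:1171--1181, 1985.

\bibitem[BDS95]{BDS95} M. de Berg, K. Dobrindt, and O. Schwarzkopf. On lazy randomized incremental construction. \emph{Discrete Comput. Geom.} 14:261--286, 1995.

\bibitem[CEGSS93]{CEGSS93} B. Chazelle, H. Edelsbrunner, L. Guibas, M. Sharir, and J. Snoeyink. Computing a face in an arrangement of line segments and related problems. \emph{SIAM J. Comput.} 22:1286--1302, 1993.

\bibitem[Cha96]{Cha96} T.~M. Chan. Optimal output-sensitive convex hull algorithms in two and three dimensions. \emph{Discrete Comput. Geom.} 16:361--368, 1996.

\bibitem[CS89]{CS89} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4:387--421, 1989.

\bibitem[GSS89]{GSS89} L.~J. Guibas, M. Sharir, and S. Sifrony. On the general motion-planning problem with two degrees of freedom. \emph{Discrete Comput. Geom.} 4:491--521, 1989.

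\bibitem[Har99]{Har99} S. Har-Peled. Multicolor combination lemma. \emph{Comput. Geom.} 12:155--176, 1999. See also: The complexity of one or many faces in the overlay of many arrangements, arXiv:2512.11445.

\bibitem[Her89]{Her89} J. Hershberger. Finding the upper envelope of $n$ line segments in $O(n\log n)$ time. \emph{Inform. Process. Lett.} 33:169--174, 1989.

\bibitem[HS86]{HS86} S. Hart and M. Sharir. Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes. \emph{Combinatorica} 6:151--177, 1986.

\bibitem[KS86]{KS86} D.~G. Kirkpatrick and R. Seidel. The ultimate planar convex hull algorithm? \emph{SIAM J. Comput.} 15:287--299, 1986.

\bibitem[LT80]{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9:615--627, 1980.

\bibitem[Niv10]{Niv10} G. Nivasch. Improved bounds and new techniques for Davenport--Schinzel sequences and their generalizations. \emph{J. ACM} 57(3), 2010.

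\bibitem[NY98]{NY98} F. Nielsen and M. Yvinec. An output-sensitive convex hull algorithm for planar objects. \emph{Internat. J. Comput. Geom. Appl.} 8:39--65, 1998.

\bibitem[SA95]{SA95} M. Sharir and P.~K. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.

\bibitem[Sze74]{Sze74} E. Szemer\'edi. On a problem of Davenport and Schinzel. \emph{Acta Arith.} 25:213--224, 1974.

\bibitem[Wan26]{Wan26} H. Wang. An optimal algorithm for computing many faces in line arrangements. In \emph{Proc. 42nd Internat. Sympos. Comput. Geom.}, 2026. arXiv:2603.04863.

\end{thebibliography}

\end{document}
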